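# Domain walls between rolls of almost every orientation in the Swift–Hohenberg equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study steady walls between two systems of convective rolls in the planar Swift–Hohenberg equation near onset. Spatial dynamics applies when the two systems share a period along the wall, which happens only for a null set of orientations. We prove that a steady wall exists for almost every pair of orientations, for all sufficiently small amplitudes. The solution is quasiperiodic along the wall and selects the zigzag wave number on both sides. It is not pinned: the wall can be displaced continuously while both systems of rolls stay fixed. It is also spectrally stable in $L^2(\mathbb R^2)$. The proof has to deal with small divisors, with infinitely many critical modes, and with rolls that are only marginally stable. Its main step is a coercivity estimate for the linearized operator, valid for all wave numbers along the wall, which allows a Newton iteration.

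## 1. Introduction and Results

We consider the Swift–Hohenberg model of convection
$$u_t=-(1+\Delta)^2u+\varepsilon^2u-u^3,\qquad r=(x,y)\in\mathbb R^2, \tag{1}$$
with $\varepsilon>0$ small. A *domain wall*, or grain boundary, is a steady solution which tends to rolls of one orientation as $x\to-\infty$, and to rolls of another orientation as $x\to+\infty$. We ask which pairs of orientations can be connected.

### 1.1 Origin of the problem

Amplitude equations for walls were derived by Manneville and Pomeau [12] in the orthogonal case, and by Malomed, Nepomnyashchy and Tribelsky [11] for general orientations. Symmetric walls were then constructed for (1) by Haragus and Scheel [5] and Scheel and Wu [15], and for Bénard–Rayleigh convection by Haragus and Iooss [4]. The orthogonal wall in convection, which has no symmetry exchanging its two sides, is the subject of Buffoni, Haragus and Iooss [3] and Iooss [7, 8]. Lloyd and Scheel [10] computed many asymmetric walls of (1). They point out that the amplitude equations give three-parameter families, and that passing to the full equation involves a phase matching problem beyond the normal form.

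All the exact and numerical walls in these works are periodic in $y$. Periodicity leaves finitely many critical modes, so that a center manifold is available. It also forces the wave numbers of the two systems along the wall to be commensurate. Hilder and Jansen [6], who study moving interfaces, impose a similar rationality condition in order to avoid small divisors. Small divisors have been overcome for quasipatterns of (1) by Braaksma, Iooss and Stolovitch [2]. We know of no earlier construction of a steady wall between incommensurate rolls, although this is the generic situation.

### 1.2 Sketch of the method and results

We write rolls with unit normal $n$ as $u=\frac{2\varepsilon}{\sqrt3}R(k\,n\cdot r)$, where $R$ is even and $2\pi$-periodic. They lie on the boundary of the zigzag instability [10, 13] when
$$\int_0^{2\pi}R'\,(1+k^2\partial_\theta^2)R'\,d\theta=0. \tag{2}$$
Throughout, $R=\cos\theta+O(\varepsilon^2)$ and $k=1+O(\varepsilon^4)$ denote the rolls satisfying (2), given by Lemma 5.

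Let $n_j=(a_j,b_j)$, $j=1,2$, be unit vectors, and put $a=(a_1,a_2)$, $b=(b_1,b_2)$. We assume that, for some $c_0>0$ and some integer $\tau\ge1$,
$$a_1,a_2>0,\qquad |b\cdot m|\ge c_0|m|^{-\tau}\quad\text{for all }m\in\mathbb Z^2\setminus\{0\}. \tag{3}$$
The amplitude equations of [11] read
$$4a_j^2A_j''=(V-A_j^2)A_j,\qquad V=2A_1^2+2A_2^2-1. \tag{4}$$
They have a positive, monotone heteroclinic $(A_1,A_2)$ from $(1,0)$ to $(0,1)$ (Lemma 9).

**Theorem 1.** *Assume (3). There is $\varepsilon_0>0$ such that for every $\varepsilon\in(0,\varepsilon_0)$ there is a smooth real function $U(X,\theta_1,\theta_2)$ on $\mathbb R\times\mathbb T^2$, analytic in $\theta$, with the following properties.*

*(i) For all $X_0,\phi_1,\phi_2\in\mathbb R$, equation (1) has the steady solution*
$$u(r)=\tfrac{2\varepsilon}{\sqrt3}\,U(\varepsilon x+X_0,\ k\,n_1\cdot r+\phi_1,\ k\,n_2\cdot r+\phi_2). \tag{5}$$

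*(ii) $U-R(\theta_1)\to0$ as $X\to-\infty$ and $U-R(\theta_2)\to0$ as $X\to+\infty$, uniformly in $\theta$ and faster than any power of $|X|$.*

*(iii) $U=A_1(X)\cos\theta_1+A_2(X)\cos\theta_2+O(\varepsilon)$ uniformly.*

**Theorem 2.** *For each solution (5), the linearized operator $-(1+\Delta)^2+\varepsilon^2-3u^2$ on $L^2(\mathbb R^2)$ has its spectrum in $(-\infty,0]$.*

The sign of $n_j$ is immaterial, and almost every $b$ is Diophantine with $\tau=2$. Hence:

**Corollary 3.** *For almost every pair of orientations, and all sufficiently small $\varepsilon$, equation (1) has a spectrally stable domain wall between rolls with these orientations. The two phases of the rolls and the position of the wall may be prescribed independently.*

**Remark 4.** No small value of $\varepsilon$ is excluded, but $\varepsilon_0$ depends on $n_1,n_2$. Condition (3) excludes rolls parallel or perpendicular to the wall. We do not address nonlinear stability. The proof uses the variational structure of (1), and we make no claim for the Navier–Stokes–Boussinesq system.

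The equation for $U$ is degenerate elliptic, and its linearization has three neutral modes, the three derivatives of $U$. Following Moser's treatment of minimal foliations [14], we write a perturbation as a modulation of the neutral modes, so that the quadratic form involves only derivatives of the modulation. Two new difficulties appear.

The first is that the three modes are coupled through terms of first order. These turn out to be curls, as in the Lagrangian property of KAM tori. The second is that (2) makes the bending energy of the rolls of fourth order. We show by a trace inequality that it still controls the second order terms concentrated at the wall.

Section 2 sets up the equation and its first integrals. Section 3 studies the heteroclinic of (4) and builds an approximate solution of any order. Section 4 contains the coercivity estimate, and Section 5 the iteration and the proofs of both theorems. Three computations are left to the Appendix.

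The main new points are:

i) the existence and spectral stability of walls with no period along the interface;

ii) the coercivity estimate of Lemma 12;

iii) the inequality $V>0$ for every ratio $a_1/a_2$ (Lemma 10), which damps rolls of all other orientations inside the wall.

## 2. General properties of the equation

### 2.1 Formulation on a cylinder

Let $\mathcal C=\mathbb R\times\mathbb T^2$, with normalized measure on $\mathbb T^2$. We write $\mathsf m g$ for the mean of $g$ in $\theta$, $\|\cdot\|$ for the $L^2$ norm, and $(f,g)=\int fg$ for the *bilinear* pairing. The indices $i,l$ run over $\{0,1,2\}$, and $j$ over $\{1,2\}$. Put $\partial_0=\partial_X$, $\partial_j=\partial_{\theta_j}$ and
$$\nabla=(\varepsilon\partial_0,0)+k(n_1\partial_1+n_2\partial_2),\qquad D=(D_x,D_y)=\varepsilon^{-1}\nabla,\qquad \mathcal L=\varepsilon^{-1}(1+\nabla\cdot\nabla).$$
Then (5) solves (1) as soon as
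$$F(U):=\mathcal L^2U-U+\tfrac43U^3=0. \tag{6}$$
On $e^{\mathrm i(\Xi X+m\cdot\theta)}$, the operators $-\mathrm i\nabla$ and $-\mathrm iD_y$ act respectively as multiplication by
$$p=(\varepsilon\Xi,0)+k\nu_m\quad\text{and}\quad \eta=k\,b\cdot m/\varepsilon,\qquad\text{where }\nu_m=m_1n_1+m_2n_2 .$$
We call $p$ the wave vector. By (3), $b_j\neq0$ and $n_1,n_2$ are linearly independent.

Fix smooth cut-offs $\zeta_1(X)+\zeta_2(X)=1$, with $\zeta_1=1$ for $X\le-1$ and $\zeta_1=0$ for $X\ge1$. Let $\langle X\rangle=(1+X^2)^{1/2}$ and $s=2\tau+10$. For functions holomorphic in $\theta$ we use the norms
$$\|g\|_{\sigma,\kappa}=\sup_{|\varsigma|_\infty<\sigma}\big\|e^{\kappa\langle X\rangle}g(X,\theta+\mathrm i\varsigma)\big\|_{H^s(\mathcal C)} .$$
The constants $c,C$, and those implied by $\lesssim$ and $O$, do not depend on $\varepsilon$, which is always assumed small enough.

### 2.2 The rolls

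**Lemma 5.** *There are $R=\rho\cos\theta+\varepsilon^2S(\theta)$ and $k^2=1+\varepsilon^4\varkappa$ such that $F(R(\theta_j))=0$ and (2) holds. Here $\rho=1+O(\varepsilon^2)$, $S$ and $\varkappa$ are analytic in $\varepsilon^2$, and $S$ is even and holomorphic for $|\operatorname{Im}\theta|<1$.*

*Proof.* Take $S$ orthogonal to $\cos\theta$. Write $g_1$ for the coefficient of $\cos\theta$ in $g$, and $g_\perp$ for the rest. The equations are
$$\varepsilon^6\varkappa^2\rho-\rho+\tfrac43(R^3)_1=0,\qquad (1+k^2\partial^2)^2S-\varepsilon^2S+\tfrac43(R^3)_\perp=0,$$
$$\pi\varkappa\rho^2=\int_0^{2\pi}S'(1+k^2\partial^2)S'\,d\theta .$$
For $\varepsilon=0$ they have the solution $\rho=1$, $S=-\frac1{192}\cos3\theta$, $\varkappa=-\frac1{512}$. The differential there is triangular and invertible, so the analytic implicit function theorem applies. ∎

For $\beta\in\mathbb C^2$, define on $L^2(\mathbb T)$
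$$\mathcal H(\beta)=\big(\varepsilon^{-1}(1+k^2\partial^2)+2\mathrm ik\beta_1\partial-\beta_2\big)^2+4R^2-1 .$$
When $\beta=\varepsilon^{-1}(n\cdot p,\ p\cdot p)$, this is the linearization of $F$ at the rolls, for the Bloch vector $p$. The following quantitative form of their marginal stability (compare [13]) is proved in Appendix A.1.

**Lemma 6.** *For real $\beta$ with $|\varepsilon\beta_1|\le k/2$, we have $\mathcal H(\beta)\ge c\min(1,|\beta|^2)$. The kernel of $\mathcal H(0)$ is spanned by $R'$. The operator $\Xi^2\,\mathcal H(a_j\Xi,\varepsilon\Xi^2)^{-1}$ is holomorphic and bounded in a disc $|\Xi|\le c$, uniformly in $\varepsilon$.*

### 2.3 First integrals

**Lemma 7.** *Let $\vartheta\in\mathbb C^2$, $|\operatorname{Im}\vartheta|_\infty<1$. If $\langle X\rangle\big(U-\sum_j\zeta_jR(\theta_j+\vartheta_j)\big)\in H^s$, then $(F(U),\partial_iU)=0$ for $i=0,1,2$.*

*Proof.* With $\mathcal V=\frac12(\mathcal LU)^2-\frac12U^2+\frac13U^4$ we have
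$$F(U)\,\partial_iU=\partial_i\mathcal V+D\cdot\big(\partial_iU\,\nabla\mathcal LU-\mathcal LU\,\nabla\partial_iU\big). \tag{7}$$
Integration leaves only boundary terms at $X=\pm\infty$. For $i=0$ these are the mean energies of the two systems of rolls, which are equal. For $i=j$ the term vanishes at one end and equals $2ka_j\,\mathsf m(R'\mathcal LR')$ at the other. This is zero by (2). ∎

**Remark 8.** The wave number is forced. Replace $kn_j$ by $k_jn_j$, and suppose that a solution $U$ converges, with its derivatives, to rolls $R_j(\theta_j)$. Then (7) shows that each pair $(R_j,k_j)$ satisfies (2). For symmetric walls, selection by first integrals is due to Lloyd and Scheel [10].

## 3. The heteroclinic and the approximate solution

For a vector $\mathbf f=(\mathbf f_1,\mathbf f_2)$ with $\mathbf f_j=(\alpha_j,\gamma_j)\in\mathbb C^2$, define the real symmetric matrix $\mathbf W(X)$ by
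$$\mathbf W\mathbf f\cdot\bar{\mathbf f}=\sum_j\big[(V+A_j^2)|\alpha_j|^2+(V-A_j^2)|\gamma_j|^2\big]+8A_1A_2\operatorname{Re}\alpha_1\bar\alpha_2. \tag{8}$$
Given $\eta\in\mathbb R$, put $Z_j=2(a_j\partial_X+\mathrm ib_j\eta)$. On $H^1(\mathbb R)$, the form $\sum_j\|Z_j\mathbf f_j\|^2+\int\mathbf W\mathbf f\cdot\bar{\mathbf f}$ splits as $q_0(\alpha_1,\alpha_2)+q_1(\gamma_1)+q_2(\gamma_2)$.

**Lemma 9.** *System (4) has a solution $A=(A_1,A_2)$ which tends exponentially to $(1,0)$ at $-\infty$ and to $(0,1)$ at $+\infty$, with $A_j>0$ and $A_1'<0<A_2'$. For every $\eta$, with $\mu_j=\alpha_j/A_j'$,*
$$q_j(\gamma)=\|A_jZ_j(\gamma/A_j)\|^2, \tag{9}$$
$$q_0(\alpha)\ge\sum_j\|A_j'Z_j\mu_j\|^2+4\int A_1A_2|A_1'A_2'|\,|\mu_1-\mu_2|^2. \tag{10}$$
*Equality holds in (10) when $\mu_1=\mu_2$ is constant.*

*Proof.* The argument is standard; see for instance [1]. Minimize
$$\int 2a_1^2A_1'^2+2a_2^2A_2'^2+\tfrac14(A_1^2+A_2^2-1)^2+\tfrac12A_1^2A_2^2$$
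among connections. A minimizing sequence may be taken nonnegative, with $A_1(0)=A_2(0)$. A weak limit has finite positive energy, so it tends to one of the two wells at each end. If it had the wrong well at one end, the limiting energy of the sequence would be at least the energy of the limit plus the infimum, which is absurd. So the limit is a minimizer.

Each $A_j\ge0$ solves a linear equation, hence is positive. The end points are hyperbolic. Since $V-A_j^2\to1$ exponentially at the end where $A_j\to0$, we have $A_j\sim Ce^{-|X|/2a_j}$ there, and $|A_j'|\lesssim A_j$.

For $\eta=0$, $q_0$ is the second variation, so it is nonnegative. Now $q_0(-|A_1'|,|A_2'|)\le q_0(A')=0$. Hence $(-|A_1'|,|A_2'|)$ solves the linearized system, and the strong maximum principle gives $|A_j'|>0$.

For compactly supported functions, (9) and (10) are identities, obtained by integrating by parts and using the equations of $A$ and $A'$. The general case follows by density and Fatou's lemma. The case of constant $\mu$ follows from $q_0(A')=0$ at $\eta=0$. ∎

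The next lemma is proved in Appendix A.2.

**Lemma 10.** $\inf_{\mathbb R}V>0$.

Put $U_0=A_1\cos\theta_1+A_2\cos\theta_2$. Then
$$4U_0^2-1=V+2A_1^2\cos2\theta_1+2A_2^2\cos2\theta_2+8A_1A_2\cos\theta_1\cos\theta_2. \tag{11}$$
Call $m$ *critical* if $|\nu_m|=1$. There are finitely many critical $m$, and $|1-|\nu_m|^2|\ge c$ for the others. Let $\mathcal E$ be the space of real functions on $\mathcal C$ which extend holomorphically in $\theta$ to some strip, where each of their derivatives decays exponentially in $X$.

**Lemma 11.** *For every integer $M\ge1$ there is a function*
$$U_{\rm app}=\sum_j\zeta_jR(\theta_j)+\sum_{n=0}^{2M}\varepsilon^n(g_n+\varepsilon^2\tilde g_n)$$
*such that $\|F(U_{\rm app})\|_{\varepsilon,\varepsilon}\le\varepsilon^{2M}$. Here $g_0=\sum_j(A_j-\zeta_j)\cos\theta_j$, the functions $g_n,\tilde g_n\in\mathcal E$ do not depend on $\varepsilon$, and $g_n$ contains only critical modes.*

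*Proof.* On the mode $m$,
$$\mathcal L=\varepsilon^{-1}(1-k^2|\nu_m|^2)+2\mathrm ik(a\cdot m)\partial_X+\varepsilon\partial_X^2 .$$
So, for $U$ of the stated form, $F(U)$ is smooth in $\varepsilon$ at $0$, with values in $\mathcal E$. At each order $n$, its noncritical part is cancelled by the choice of $\tilde g_n$, which only requires dividing by $(1-|\nu_m|^2)^2$. At order $0$ the critical part vanishes by (4), since the other harmonics of $U_0^3$ have $|\nu_m|>1$.

Suppose that $F(U)=\varepsilon^nf+O(\varepsilon^{n+1})$ with $n\ge1$. Lemma 7 gives $(f,\partial_iU_0)=0$. We must solve, for $g_n$, the critical part of
$$4(a\cdot\partial_\theta)^2\partial_X^2g_n+(4U_0^2-1)g_n=-f .$$
Two unit vectors which differ by $\pm2n_j$ or by $\pm n_1\pm n_2$ both belong to $\{\pm n_1,\pm n_2\}$. By (11), every other critical mode therefore decouples. It is governed by $-4(a\cdot m)^2\partial_X^2+V$, which is invertible by Lemma 10.

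On $\sum_j(\alpha_j\cos\theta_j-\gamma_j\sin\theta_j)$ we find the operators of $q_0,q_1,q_2$ at $\eta=0$, with right sides orthogonal to $A'$, $A_1$, $A_2$ respectively. The first operator is self-adjoint and Fredholm, and its kernel is $\mathbb RA'$ by (10). So that equation has an exponentially decaying solution. The second equation, with right side $f_1$, is solved by
$$\gamma_1(X)=-A_1(X)\int_{-\infty}^X\frac{1}{4a_1^2A_1(t)^2}\int_{-\infty}^tA_1f_1\;dt .$$
This decays exponentially at both ends, because $\int A_1f_1=0$. The third equation is symmetric to the second. ∎

## 4. Study of the linearized operator

In this section $U$ is complex valued, of the form
$$U=U_{\rm app}(X,\theta+\mathrm i\varsigma)+Y,\qquad |\varsigma|_\infty\le\varepsilon,\qquad \|\langle X\rangle^4Y\|_{H^s}\le\varepsilon^2. \tag{12}$$
Constants may depend on $M$. We set
$$E=F(U),\quad \mathsf e=\|\langle X\rangle^4E\|_{H^s},\quad \psi_i=\partial_iU,\quad \chi_i=\mathcal L\psi_i,\quad H=\mathcal L^2+4U^2-1,$$
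so that $H\psi_i=\partial_iE$. The symmetric bilinear form of $H$ is
$$Q(v,v')=(\mathcal Lv,\mathcal Lv')+((4U^2-1)v,v').$$
It is defined on the space $\mathcal D$ with norm $\|v\|_{\mathcal D}^2=\|v\|^2+\|\mathcal Lv\|^2$.

### 4.1 Modulations of the neutral modes

Put $Z_j=2n_j\cdot D$ and $T_j=-\varepsilon a_j^{-2}D_y^2$. Then
$$\varepsilon D\cdot D=-T_j+\frac{\varepsilon}{4a_j^2}Z_j(Z_j-4b_jD_y). \tag{13}$$
On the mode $m$, after removing the factor $e^{-\mathrm ik(a\cdot m)X/\varepsilon}$, the operator $D_x$ becomes $\partial_X$. Then $Z_j$ becomes the operator of Section 3, and $T_j$ is the number $t_j=\varepsilon\eta^2/a_j^2$. Estimates "mode by mode" refer to this reduction.

Let $I_1=\{X\le0\}$ and $I_2=\{X\ge0\}$. A *modulation* is a triple $w=(w_0,w_1,w_2)$ of continuous maps $\mathbb R\to L^2(\mathbb T^2)$ such that:

- $D_xw_0=0$, and $w_0$ contains only modes with $|\eta|\le1$;
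- $w_j$ contains only modes with $|\eta|\le\varepsilon^{-1/2}$;
- $w_j\in L^2(I_j)$, $Z_jw_j=0$ outside $I_j$, and $Z_jw_j,\,Z_j^2w_j\in L^2(\mathcal C)$.

We measure it by the seminorm
$$[w]^2=\|D_yw_0(0)\|^2_{L^2(\mathbb T^2)}+\sum_j\Big(\|Z_jw_j\|^2+\|Z_j^2w_j\|^2+\|T_jw_j\|_{L^2(I_j)}^2\Big).$$
On a half-line, $\sup|g|^2\le2\|g\|\|g'\|$. Applying this mode by mode to $T_j^{1/2}w_j$ and to $Z_jw_j$, we get for every $X$, with norms in $L^2(\mathbb T^2)$,
$$\|Dw_0(X)\|+\|Z_jw_j(X)\|+\|T_jw_j(X)\|+\varepsilon^{1/2}\|Dw_j(X)\|\lesssim[w]. \tag{14}$$
Let $c_i=\mathsf mw_i(0)$. Use Hardy's inequality for the mode $0$, and (3) together with (14) for the other modes. This gives
$$|(g,w_i-c_i)|\lesssim\|\langle X\rangle g\|_{H^\tau}\,[w]. \tag{15}$$

We abbreviate $w\psi=\sum_iw_i\psi_i$. A *decomposition* of $v\in\mathcal D$ is a pair $(w,z)$, with $w$ a modulation and $z\in\mathcal D$, such that $v=w\psi+z$. To it we attach
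$$\mathcal N^2=[w]^2+\|z\|_{\mathcal D}^2,\qquad \tilde v=\bar w\psi+\bar z .$$
For real $U$ we have $\tilde v=\bar v$. Fix $\omega\in C_c^\infty(\mathbb R)$ with $0\le\omega\le1$ and $\omega=1$ on $[-1,1]$. The goal of this section is the following estimate.

**Lemma 12.** *Assume (12), $0<\lambda\le\varepsilon$, $0\le\lambda'\le\lambda$ and $\mathsf e\le\varepsilon\lambda$. Then every $v\in\mathcal D$ has a decomposition such that*
$$\operatorname{Re}\big[Q(v,\tilde v)+((\lambda\omega^2+\lambda')v,\tilde v)\big]\ge c\Big(\mathcal N^2+\lambda\|\langle X\rangle^{-1}w\|^2+\lambda'\big(\|v\|^2+\|\tilde v\|^2\big)\Big). \tag{16}$$

**Strategy.** In §4.2 we introduce a model form, of Newell–Whitehead–Segel type, for the envelopes of the two systems of rolls. We prove its coercivity in §4.3 and compare it with $Q$ in §4.4. The decomposition is then chosen by minimizing $\mathcal N$.

### 4.2 Envelopes

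Let $\Pi$ be the Fourier projection on the box of wave vectors
$$\mathcal B=\{|p_x|\le K_0\varepsilon^{2/5},\ |p_y|\le\varepsilon^{2/5}\},\qquad K_0=2+\max_j|b_j/a_j| .$$
If $g$ contains only modes with $|\eta|\le\varepsilon^{-3/5}$, then
$$\|(1-\Pi)g\|\lesssim\varepsilon^{3/5}\|Z_jg\|. \tag{17}$$
For $\mathbf f:\mathcal C\to\mathbb C^4$ define
$$\iota\mathbf f=\sum_j(\alpha_j\cos\theta_j-\gamma_j\sin\theta_j),\qquad (\mathbf L\mathbf f)_j=(-Z_j\gamma_j-T_j\alpha_j,\ Z_j\alpha_j-T_j\gamma_j),$$
$$q(\mathbf f)=\|\mathbf L\mathbf f\|^2+\int\mathbf W\mathbf f\cdot\bar{\mathbf f},\qquad \|\mathbf f\|_{\mathbf L}^2=\|\mathbf f\|^2+\|\mathbf L\mathbf f\|^2 .$$
Each $z\in\mathcal D$ splits uniquely as $z=\iota\mathbf f+z_\infty$, where $\mathbf f=\Pi\mathbf f$ and $z_\infty$ has no wave vector in the four boxes $\pm kn_j+\mathcal B$. This splitting is orthogonal in $L^2$ and in $\mathcal D$, and $\|\iota\mathbf f\|^2=\frac12\|\mathbf f\|^2$.

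On $\mathcal B$ we have $\varepsilon|D|\lesssim\varepsilon^{2/5}$ and $T_j\lesssim\varepsilon^{-1/5}$. Hence (13) and $k=1+O(\varepsilon^4)$ give, for $\mathbf f=\Pi\mathbf f$,
$$\|\mathcal L\iota\mathbf f-\iota\mathbf L\mathbf f\|\lesssim\varepsilon^{2/5}\sum_j\big(\|Z_j\mathbf f_j\|+\|\mathbf f_j\|\big)\lesssim\varepsilon^{1/5}\|\mathbf f\|_{\mathbf L}. \tag{18}$$
In particular $\|\mathbf f\|_{\mathbf L}\lesssim\|z\|_{\mathcal D}$.

The neutral modes $\boldsymbol\psi_i$ of the model, and $\boldsymbol\chi_i=\mathbf L\boldsymbol\psi_i$, are given by
$$(w\boldsymbol\psi)_j=(w_0A_j',\ w_jA_j),\qquad (w\boldsymbol\chi)_j=2a_j(-w_jA_j',\ w_0A_j'').$$
They satisfy $(\mathbf L^2+\mathbf W)\boldsymbol\psi_i=0$. Hardy's inequality, mode by mode, gives
$$\|\langle X\rangle^{-1}w\|\lesssim\|\omega\,w\boldsymbol\psi\|+[w]. \tag{19}$$

We write $O_{\rm loc}(t)$ for a function bounded by $Ct\langle X\rangle^{-2}$. For the differential expressions in $U$ of order at most four that occur below, the same bounds hold for $s-6=2\tau+4$ further derivatives $\partial_i$. Let $\mathcal R_0$ denote any term $O_{\rm loc}(\varepsilon)$. Let $\mathcal R_j$ denote any term $O_{\rm loc}(\varepsilon)+\zeta_j(X)g(\theta_j)$, where $g$ and its derivatives are $O(\varepsilon)$. Lemmas 5 and 11 and (12) give
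$$\begin{gathered}U=U_0+\mathcal R_1+\mathcal R_2,\qquad \mathcal LU=-\sum_j2a_jA_j'\sin\theta_j+\mathcal R_1+\mathcal R_2,\\ \psi_i=\iota\boldsymbol\psi_i+\mathcal R_i,\qquad\chi_i=\iota\boldsymbol\chi_i+\mathcal R_i .\end{gathered} \tag{20}$$

We shall need the commutators $G=\sum_i[\mathcal L,w_i]\psi_i$ and $K=\sum_i[\mathcal L,w_i]\chi_i$. Their model versions $\mathbf G=\sum_i[\mathbf L,w_i]\boldsymbol\psi_i$ and $\mathbf K=\sum_i[\mathbf L,w_i]\boldsymbol\chi_i$ are
$$\mathbf G_j=(-A_jZ_jw_j-A_j'T_jw_0,\ \ A_j'Z_jw_0-A_jT_jw_j),$$
$$\mathbf K_j=2a_j(A_j'T_jw_j-A_j''Z_jw_0,\ \ -A_j'Z_jw_j-A_j''T_jw_0).$$
By (14), the functions $\mathbf G_j$, $\mathbf K_j$, $Z_j\mathbf G_j$, $Z_j\mathbf K_j$ are $O([w])$ in $L^2$. Now
$$[\mathcal L,w_i]g=\sum_jk(Z_jw_i)\,\partial_jg+2\varepsilon(D_xw_i)\,\partial_0g+\varepsilon(D\cdot Dw_i)\,g .$$
Insert (13) and (20) in this formula. A term $O_{\rm loc}(\varepsilon)Dw_i$ is $O(\varepsilon^{1/2}[w])$ in $L^2$, by (14). The nonlocalized part of $\mathcal R_j$ is multiplied only by $Z_jw_j$ and by $\varepsilon D\cdot Dw_j$. With (17) we obtain
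$$\|G-\iota\mathbf G\|+\|K-\iota\mathbf K\|+\|(1-\Pi)\mathbf G\|+\|(1-\Pi)\mathbf K\|\lesssim\varepsilon^{1/2}[w]. \tag{21}$$
Since $\mathcal L(w\psi)=w\chi+G$, it follows that $w\psi\in\mathcal D$ and
$$\|w\psi-\iota(w\boldsymbol\psi)\|+\|\mathcal L(w\psi)-\iota\mathbf L(w\boldsymbol\psi)\|\lesssim\varepsilon^{1/2}\big(\|w\boldsymbol\psi\|+[w]\big). \tag{22}$$

### 4.3 Coercivity of the model

**Lemma 13.** *Suppose that $\|\mathbf g\|_{\mathbf L}<\infty$ and that $\mathbf g$ contains only modes with $|\eta|\le\varepsilon^{-3/5}$. Then there is a modulation $w$ such that*
$$[w]^2+\|\mathbf g-w\boldsymbol\psi\|_{\mathbf L}^2\lesssim q(\mathbf g).$$

*Proof.* We argue mode by mode, with constants independent of $\eta$. The modes can then be summed, because $w\boldsymbol\psi\in L^2$. Write $\mathbf g_j=(\alpha_j,\gamma_j)$.

We use an elementary inequality. On an interval of fixed length, for real $\sigma_1,\sigma_2$,
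$$\min(1,|\sigma_1-\sigma_2|^2)\sum_j\|g_j\|^2\lesssim\sum_j\|g_j'+\mathrm i\sigma_jg_j\|^2+\|g_1-g_2\|^2. \tag{23}$$
Indeed, up to an error controlled by the right side, $g_j$ is a multiple of $e^{-\mathrm i\sigma_jX}$. The Gram matrix of these two exponentials is bounded below by $c\min(1,|\sigma_1-\sigma_2|^2)$.

Fix $X_*\ge1$ such that the $\alpha$-block of $\mathbf W$ is at least $\frac12$ outside $I_*=[-X_*,X_*]$. We also require $V-A_1^2\ge\frac12$ for $X\ge X_*$, and $V-A_2^2\ge\frac12$ for $X\le-X_*$. Let $d\in(0,1)$ be a small number, chosen in Step 3. In Steps 1–3 we assume $\varepsilon\eta^2\le d$, and the constants do not depend on $d$.

*Step 1: the position.* We have
$$\|\alpha\|^2+\sum_j\|Z_j\alpha_j\|^2\lesssim q_0(\alpha)+\|\alpha\|_{L^2(I_*)}^2. \tag{24}$$
Since $b_1/a_1\ne b_2/a_2$, (10) and (23) give $\min(1,\eta^2)\|\mu\|^2_{L^2(I_*)}\lesssim q_0(\alpha)$.

If $|\eta|>1$, take $w_0=0$. If $|\eta|\le1$, let $w_0$ be the mean of $\mu_1$ on $I_*$. In this case (10) controls $\mu_j'$ and $\mu_1-\mu_2$ on $I_*$, so Poincaré's inequality gives $\|\alpha-w_0A'\|_{L^2(I_*)}^2\lesssim q_0(\alpha)$. Moreover $q_0(w_0A')\lesssim\eta^2|w_0|^2\lesssim q_0(\alpha)$.

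In both cases, (24) applied to $\alpha^*=\alpha-w_0A'$ yields
$$\eta^2|w_0|^2+\|\alpha^*\|^2+\sum_j\|Z_j\alpha_j^*\|^2\lesssim q_0(\alpha).$$

*Step 2: the phases.* We treat $j=1$; the case $j=2$ is symmetric. Remove a factor $e^{-\mathrm i\eta b_1X/a_1}$, so that $Z_1=2a_1\partial_X$, and put $\phi=\gamma_1/A_1$. Let $w_1$ be the convolution of $\phi(\min(X,-1))$ with a fixed mollifier supported in $[-1,1]$. Then $w_1$ is constant for $X\ge0$, and by (9)
$$\|w_1'\|^2+\|w_1''\|^2+\|\phi-w_1\|_{L^2(X<X_*)}^2\lesssim\|\phi'\|^2_{L^2(X<X_*)}\lesssim q_1(\gamma_1).$$
For $\gamma_1^*=\gamma_1-A_1w_1$, (9) then gives $q_1(\gamma_1^*)\lesssim q_1(\gamma_1)$. By the choice of $X_*$,
$$\|\gamma_1^*\|^2+\|Z_1\gamma_1^*\|^2\lesssim q_1(\gamma_1^*)+\|\gamma_1^*\|^2_{L^2(X<X_*)}\lesssim q_1(\gamma_1).$$
Also $t_1^2\|w_1\|^2_{L^2(I_1)}\lesssim t_1^2\|\gamma_1\|^2+q_1(\gamma_1)$. Together with Step 1, this proves
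$$[w]^2+\|\mathbf g-w\boldsymbol\psi\|^2_{\mathbf L}\lesssim\Sigma:=q_0(\alpha)+\sum_j\big(q_j(\gamma_j)+t_j^2\|\gamma_j\|^2\big).$$

*Step 3: the coupling.* Expanding $\|\mathbf L\mathbf g\|^2$ gives
$$q(\mathbf g)\ge\Sigma-4\sum_jt_j\|Z_j\gamma_j\|\,\|\alpha_j\| .$$
The last sum vanishes if $\eta=0$. Otherwise, Step 1 gives $\|\alpha_j\|\lesssim(1+|\eta|^{-1})\Sigma^{1/2}$. The trace inequality gives $t_j\sup|w_j|^2\lesssim\Sigma$. Since $Z_j\gamma_j=Z_j\gamma_j^*+A_jZ_jw_j+2a_jA_j'w_j$, it follows that $\|Z_j\gamma_j\|\lesssim t_j^{-1/2}\Sigma^{1/2}$. The sum is thus $O(d^{1/2}+\varepsilon^{1/2})\Sigma$. We fix $d$ so small that $q(\mathbf g)\ge\Sigma/2$.

*Step 4: the range $d<\varepsilon\eta^2\le\varepsilon^{-1/5}$.* Here we take $w=0$. We have
$$\mathrm i\eta\Big(\frac{b_1}{a_1}-\frac{b_2}{a_2}\Big)\alpha_1\bar\alpha_2=\frac{Z_1\alpha_1}{2a_1}\,\bar\alpha_2+\alpha_1\frac{\overline{Z_2\alpha_2}}{2a_2}-(\alpha_1\bar\alpha_2)' .$$
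So the integral of the last term in (8) is bounded by $C|\eta|^{-1}(1+\varepsilon\eta^2)\|\mathbf g\|_{\mathbf L}^2\lesssim\varepsilon^{2/5}\|\mathbf g\|_{\mathbf L}^2$.

The rest of $q$ is a sum over $j$. With $f_\pm=\alpha_j\pm\mathrm i\gamma_j$, identity (9), used at shifted values of $\eta$, shows that its $j$-th term equals
$$\tfrac12\sum_\pm\|A_j(Z_j\pm\mathrm it_j)(f_\pm/A_j)\|^2+\tfrac12\|A_j(f_++f_-)\|^2 .$$
Take $j=1$, and apply (23) to $f_+/A_1$ and $-f_-/A_1$ on unit intervals which tile $(-\infty,X_*]$. Since $t_1\ge d$, the term above controls $\|\mathbf g_1\|^2_{L^2(X<X_*)}$. Its potential is at least $\frac12$ for $X\ge X_*$, so it controls $\|\mathbf g_1\|^2+\|(\mathbf L\mathbf g)_1\|^2$. The case $j=2$ is symmetric. ∎

### 4.4 Comparison with the model

**Lemma 14.** *For every decomposition $v=w\psi+z$, with $z=\iota\mathbf f+z_\infty$,*
$$Q(v,\tilde v)=\tfrac12q(w\boldsymbol\psi+\mathbf f)+\|\mathcal Lz_\infty\|^2+\int V|z_\infty|^2+O\Big(\big(\varepsilon^{1/10}+\tfrac{\mathsf e}{\varepsilon}\big)\mathcal N^2+\mathsf e\,\|\langle X\rangle^{-1}w\|^2\Big).$$

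*Proof.* Split $(w,z)$ into real and imaginary parts. Since $Q$ is symmetric, the mixed terms cancel. So we may assume that $w$ and $z$ are real, and then $\tilde v=v$. We call a term *negligible* if it obeys the stated error bound. By (14), this is the case for the integral of $O_{\rm loc}(\mathsf e)$ against $w_iw_l$, $w_iz$ or $w_lDw_i$.

*Step 1: terms quadratic in $z$.* By (18) and (20), it suffices to prove that
$$\int(4U_0^2-1)|z|^2=\tfrac12\int\mathbf W\mathbf f\cdot\bar{\mathbf f}+\int V|z_\infty|^2+O(\varepsilon^{1/10})\|z\|^2_{\mathcal D}. \tag{25}$$
All three integrals are bounded forms on $L^2$. Within the allowed error, we may therefore remove from $z$ the frequencies where $|\mathcal L|>\varepsilon^{-1/10}$. We may also replace the Lipschitz functions $V$, $A_j^2$, $A_1A_2$ by mollifications with spectrum in $|\Xi|\le\varepsilon^{-1/10}$.

By (11), two wave vectors $p,p'$ now interact only if
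$$|p|,\,|p'|=1+O(\varepsilon^{9/10}),\qquad p-p'=k\nu+(O(\varepsilon^{9/10}),0),$$
for some $\nu\in\{0,\pm2n_j,\pm n_1\pm n_2\}$. There are three cases.

- If $\nu=\pm n_1\pm n_2$, the unit circles centered at $0$ and $\nu$ cross transversally. So $p$ and $p'$ are within $O(\varepsilon^{9/10})$ of $\{\pm n_1,\pm n_2\}$, and both lie in the boxes.
- If $\nu=\pm2n_j$, the parallelogram law gives $p+p'=O(\varepsilon^{9/20})$. Since $9/20>2/5$, both again lie in the boxes.
- If $\nu=0$, then $p_y=p_y'$. By the choice of $K_0$, the vertical sides of the boxes are at distance at least $c\varepsilon^{2/5}$ from the unit circle. So $p$ lies in a box exactly when $p'$ lies in the same box.

Thus $z_\infty$ interacts only with itself, through $V$. The interactions between the boxes are found by averaging the explicit trigonometric factors in $(4U_0^2-1)|\iota\mathbf f|^2$, which gives one half of (8). This proves (25).

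*Step 2: mixed terms.* Integration by parts gives
$$Q(w\psi,z)=(G,\mathcal Lz)+(K,z)+\sum_i(w_i\partial_iE,z).$$
In the same way, the polar form of $q$ at $(w\boldsymbol\psi,\mathbf f)$ equals $(\mathbf G,\mathbf L\mathbf f)+(\mathbf K,\mathbf f)$. By (18) and (21), the first expression is one half of the second, up to negligible terms.

*Step 3: terms quadratic in $w$.* For the model, (9) and the case of equality in (10) give
$$q(w\boldsymbol\psi)=\|\mathbf G\|^2+\sum_j\frac{4\varepsilon}{a_j}\int(A_j'^2-A_jA_j'')\,D_yw_j\,D_yw_0=\|\mathbf G\|^2+O(\varepsilon^{1/2}[w]^2).$$
For $Q$ we have the following identity, proved in Appendix A.3:
$$Q(w\psi,w\psi)=\int G^2+\sum_{i,l}\int\Big(-2\varepsilon\psi_i\chi_l\,Dw_i\cdot Dw_l+w_l\,Dw_i\cdot J_{il}+w_iw_l\,\psi_i\partial_lE\Big), \tag{26}$$
where
$$J_{il}=\partial_iP_l-\partial_lP_i,\qquad P_l=\chi_l\nabla U+\psi_l\nabla\mathcal LU,\qquad D\cdot J_{il}=\psi_l\partial_iE-\psi_i\partial_lE. \tag{27}$$
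By (21), $\int G^2=\frac12\|\mathbf G\|^2+O(\varepsilon^{1/2}[w]^2)$. It remains to show that the first two terms in the sum of (26) are negligible.

We claim that
$$\mathsf mP_j=O_{\rm loc}(\varepsilon),\qquad \mathsf m(\psi_i\chi_l)=O_{\rm loc}(\varepsilon)\quad\text{for }i,l\in\{1,2\}. \tag{28}$$
By (20), each of these products is a combination of terms $\sin\theta_j\cos\theta_{j'}$, of mean zero, plus $\mathcal R_1+\mathcal R_2$. The limits of the means at $X=\pm\infty$ are multiples of $\mathsf m(R'\mathcal LR')$, which vanishes by (2). This proves (28).

Next we write $J_{il}$ as a curl. We have $J_{ii}=0$. Let $i<l$ and $J=J_{il}=(J^x,J^y)$. By (20), $J=O_{\rm loc}(1)$. Put $J^\circ=J-\mathsf mJ$, and use (3) to define
$$\Psi=(k\,b\cdot\partial_\theta)^{-1}J^{\circ,x}.$$
This function has mean zero, and its Fourier coefficients are $O(|m|^{-\tau-4}\langle X\rangle^{-2})$. The divergence relation in (27) gives
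$$J^\circ=\varepsilon(D_y\Psi,-D_x\Psi)+O_{\rm loc}(\mathsf e).$$
Integrating the mean of the same relation from $\pm\infty$ gives $\mathsf mJ^x=O_{\rm loc}(\mathsf e)$. The first relation in (27) gives $\mathsf mJ^y_{12}=0$ and $\mathsf mJ^y_{0j}=\partial_X\mathsf mP_j^y$. Therefore
$$J_{il}=\varepsilon(D_y\Phi_{il},-D_x\Phi_{il})+O_{\rm loc}(\mathsf e),\qquad \Phi_{12}=\Psi_{12},\quad\Phi_{0j}=\Psi_{0j}-\varepsilon^{-1}\mathsf mP_j^y,$$
with $\Phi_{li}=-\Phi_{il}$. By (28), $\Phi_{il}=O_{\rm loc}(1)$. Up to a negligible term,
$$\int w_l\,Dw_i\cdot J_{il}=\varepsilon\int\Phi_{il}\,(D_xw_l\,D_yw_i-D_yw_l\,D_xw_i).$$

All the remaining terms now have the form $\varepsilon\int g\,D_\bullet w_i\,D_\bullet w_l$, where $g=\psi_i\chi_l$ or $g=\Phi_{il}$, and each $D_\bullet$ is $D_x$ or $D_y$.

If $i=0$ or $l=0$, then $g=O_{\rm loc}(1)$, and (14) bounds the term by $C\varepsilon^{1/2}[w]^2$.

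If $i,l\in\{1,2\}$, the product of the two derivatives contains only modes with $|k\,b\cdot m|\le2\varepsilon^{1/2}$. So we may project $g$ on these modes. The mode $0$ of $g$ is $O_{\rm loc}(\varepsilon)$ by (28). The other modes have $m_1m_2\ne0$, so they do not involve the nonlocalized part of $g$. By (3) they also have $|m|\ge c\varepsilon^{-1/2\tau}$. The projection of $g$ is thus $O_{\rm loc}(\varepsilon^{1/2})$, and (14) again gives the bound $C\varepsilon^{1/2}[w]^2$. ∎

### 4.5 Proof of Lemma 12

We may assume $v\neq0$. Choose a decomposition for which $\mathcal N^2$ exceeds its infimum by at most $\epsilon'>0$, and put $\mathbf g=w\boldsymbol\psi+\mathbf f$. Lemma 13 gives $\mathbf g=w^*\boldsymbol\psi+\mathbf f^*$, with $[w^*]^2+\|\mathbf f^*\|^2_{\mathbf L}\lesssim q(\mathbf g)$.

With $z^*=z+(w-w^*)\psi$, the pair $(w^*,z^*)$ is another decomposition of $v$. Since $(w-w^*)\boldsymbol\psi=\mathbf f^*-\mathbf f$, (18) and (22) show that
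$$\|z^*-z_\infty-\iota\mathbf f^*\|+\|\mathcal Lz^*-\mathcal Lz_\infty-\iota\mathbf L\mathbf f^*\|\lesssim\varepsilon^{1/5}\big(\mathcal N+q(\mathbf g)^{1/2}\big).$$
By near minimality,
$$\mathcal N^2\le\epsilon'+C\big(q(\mathbf g)+\|z_\infty\|_{\mathcal D}^2+\varepsilon^{2/5}\mathcal N^2\big).$$
Lemmas 10 and 14, and $\mathsf e\le\varepsilon\lambda\le\varepsilon^2$, now give
$$\operatorname{Re}Q(v,\tilde v)\ge c\,\mathcal N^2-C\varepsilon\lambda\|\langle X\rangle^{-1}w\|^2-C\epsilon'. \tag{29}$$

Let $\varpi$ be either $\omega$ or $1$, and put $\mathbf h=\varpi\,w\boldsymbol\psi$. By (19), $\|Z_j\mathbf h_j\|\lesssim\|\mathbf h\|+[w]$. By (17) and (20), the functions $\varpi v$ and $\varpi\tilde v$ differ from $\iota\Pi\mathbf h$ and from its conjugate, respectively, by $O(\varepsilon^{3/5}\|\mathbf h\|+\mathcal N)$ in $L^2$. Hence
$$\operatorname{Re}(\varpi^2v,\tilde v)\ge\tfrac14\|\mathbf h\|^2-C\mathcal N^2,\qquad \|\varpi v\|+\|\varpi\tilde v\|\lesssim\|\mathbf h\|+\mathcal N .$$
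Combining this with (19) and (29), we get (16) up to the term $C\epsilon'$. For every decomposition, the right side of (16) is at least $c\lambda\|\langle X\rangle^{-1}v\|^2>0$. So this term is absorbed when $\epsilon'$ is small enough. ∎

## 5. Construction of the wall

### 5.1 Behavior at infinity

Let $H_j=\mathcal L^2+4R(\theta_j)^2-1$. Let $\mathcal P_1$ be the projection on the modes $|m_2|\le N$, and $\mathcal P_2$ the projection on the modes $|m_1|\le N$. Then $\mathcal P_j$ commutes with $H_j$.

**Lemma 15.** *Let $N\ge1$ and $0<\kappa\le1$. Let $v=\mathcal P_jv$ be real and supported in the half-cylinder $X\le1$ if $j=1$, or $X\ge-1$ if $j=2$. Suppose that $\langle X\rangle^{-1}v\in L^2$ and that $f=H_jv$ satisfies $e^{\kappa|X|}f\in L^2$. Then $v=c_j\zeta_jR'(\theta_j)+v'$, where $c_j\in\mathbb R$ and*
$$|c_j|+\|e^{\kappa'|X|}v'\|\lesssim\kappa'^{-2}\|e^{\kappa|X|}f\|+\|\langle X\rangle^{-1}v\|,\qquad\kappa'=c\,\kappa N^{-4\tau}.$$
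*The constants do not depend on $N$ or $\kappa$.*

*Proof.* Take $j=1$. After Fourier transformation in $(X,\theta_2)$, $H_1$ becomes the operator $\mathcal H$ of §2.2, with Bloch vector $p=(\varepsilon\Xi,0)+km_2n_2$. For real $\Xi$, a unitary conjugation adds a multiple of $kn_1$ to $p$, so that $|n_1\cdot p|\le k/2$.

If $m_2\ne0$, or if this multiple is not zero, (3) gives $|p_y|\ge cN^{-\tau}$. Otherwise $\beta_1=a_1\Xi$. By Lemma 6, $\mathcal H\ge cN^{-4\tau}$, except when $m_2=0$ and $\Xi$ lies well inside the disc of that lemma. Since the potential is bounded, this improves to $\mathcal H\ge cN^{-4\tau}(1+\mathcal L^2)$.

Replacing $\Xi$ by $\Xi+\mathrm it$, with $|t|\le1$, changes the symbol of $\mathcal L$ by $O(|t|)(1+|\mathcal L|)$. It follows that $\mathcal H^{-1}$ is holomorphic for $|\operatorname{Im}\Xi|\le\kappa'$, except for a pole of order at most two at $\Xi=0$, $m_2=0$. On the boundary of this strip its norm is $O(\kappa'^{-2})$.

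The transform of $v$ is defined for $\operatorname{Im}\Xi=\kappa'$, where it equals $\mathcal H^{-1}\hat f$. Moving the line of integration to $\operatorname{Im}\Xi=-\kappa'$ gives
$$v=r_0(\theta_1)+Xr_1(\theta_1)+v'',\qquad\|e^{-\kappa'X}v''\|\lesssim\kappa'^{-2}\|e^{\kappa|X|}f\| ,$$
where the residue $r_0+Xr_1$ is annihilated by $H_1$. Since $\langle X\rangle^{-1}v\in L^2$, we have $r_1=0$. Then $r_0=c_1R'$ by Lemma 6. The bound on $c_1$ follows by restriction to $[-1,0]$, and the bound on $v'$ follows from the support of $v$. ∎

### 5.2 One step of the iteration

Below, $\Gamma$ denotes a quantity $(N/\varepsilon\delta\kappa)^{C_*}$. The exponent $C_*$ may increase from line to line, but depends only on $\tau$. Constant factors, including those which depend on $M$, are absorbed in one power of $\varepsilon^{-1}$.

**Lemma 16.** *Let $0<2\delta<\sigma\le\varepsilon$, $0<\kappa\le\varepsilon$, $N\ge1$ and $e^{-\delta N}\le\lambda\le(\varepsilon\kappa)^8$. Let $U=U_{\rm app}+Y$ be real for real $\theta$, with*
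$$\|Y\|_{\sigma,\kappa}\le1,\qquad\|\langle X\rangle^4Y\|_{\sigma,0}\le\varepsilon^2,\qquad\|F(U)\|_{\sigma,\kappa}\le\lambda^{3/2}.$$
*Put $\sigma_+=\sigma-2\delta$ and $\kappa_+=\varepsilon\delta\kappa N^{-4\tau}$. Then there is a real $h$ such that*
$$\|h\|_{\sigma_+,\kappa_+}\le\Gamma\lambda,\qquad\|F(U+h)\|_{\sigma_+,\kappa_+}\le\Gamma\lambda^2 .$$

*Proof.* *Step 1: a regularized linear equation.* Consider the translates of $U$ by $\vartheta\in\mathbb C^2$, with $|\operatorname{Im}\vartheta|_\infty<\sigma$. Up to a real translation they satisfy (12), with $\mathsf e\lesssim\kappa^{-4}\lambda^{3/2}\le\varepsilon^4\lambda$. Let $0<\lambda'\le\lambda$. By Lemma 12, the operators $H_\vartheta+\lambda\omega^2+\lambda'$ satisfy
$$\|(H_\vartheta+\lambda\omega^2+\lambda')v\|\ge c\lambda'\|v\| .$$
They differ from each other by bounded potentials, holomorphic in $\vartheta$. For $\vartheta=0$ the operator is self-adjoint, hence invertible. By continuity all of them are invertible.

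The solution of $(H_\vartheta+\lambda\omega^2+\lambda')v_\vartheta=-E_\vartheta$ is holomorphic in $\vartheta$. For real $\vartheta$ it is the translate of the real function $v_0$. So it is the holomorphic extension of $v_0$.

Apply (16) to $v_\vartheta$. By Lemma 7 we may subtract constants from the $w_i$ in $(E_\vartheta,\tilde v_\vartheta)$. Then (15) gives $|(E_\vartheta,\tilde v_\vartheta)|\lesssim\mathsf e\,\mathcal N$. Hence $\mathcal N\lesssim\mathsf e$, and
$$\|\langle X\rangle^{-1}v_\vartheta\|\lesssim\mathsf e\,\lambda^{-1/2}\lesssim\kappa^{-4}\lambda ,$$
uniformly in $\vartheta$ and $\lambda'$. A weak limit as $\lambda'\to0$ gives a real $v$, with the same bounds, such that
$$Hv=-E-\lambda\omega^2v. \tag{30}$$
Cauchy's estimates control the derivatives in $\theta$. Equation (30) is of fourth order in $X$, with leading term $\varepsilon^2\partial_X^4$. So it controls the derivatives in $X$, by the usual interpolation inequalities on unit intervals. We obtain
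$$\|\langle X\rangle^{-1}\partial^\mu v\|_{\sigma-\delta,0}\le\Gamma\lambda\qquad\text{for all multi-indices }|\mu|\le4. \tag{31}$$

*Step 2: localization.* Put $v_j=\zeta_jv$ and $B_j=4(U^2-R(\theta_j)^2)$. On the support of $\zeta_j$, the function $B_j$ decays like $e^{-\kappa|X|}$. We have
$$H_jv_j=f_j:=[\mathcal L^2,\zeta_j]v-\zeta_j(E+\lambda\omega^2v+B_jv),\qquad\|f_j\|_{\sigma-\delta,\kappa/2}\le\Gamma\lambda .$$
Lemma 15 gives $\mathcal P_jv_j=c_j\zeta_jR'(\theta_j)+v_j'$, with $|c_j|+\|e^{\kappa'|X|}v_j'\|\le\Gamma\lambda$.

On $[n,n+1]\times\mathbb T^2$, the function $v_j'$ is thus bounded by $\Gamma\lambda e^{-\kappa'|n|}$ in $L^2$. By (31), it is bounded there by $\Gamma\lambda\langle n\rangle$ in $H^{s+4}$, in the strip of width $\sigma-\delta$. We interpolate first in the Sobolev index, and then in the width of the strip, by Hölder's inequality for the Fourier series. This gives the bound $\Gamma\lambda\langle n\rangle e^{-c\delta\kappa'|n|}$ in $H^s$, in the strip of width $\sigma_+$. Therefore $\|v_j'\|_{\sigma_+,\kappa_+}\le\Gamma\lambda$. The function
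$$h=\sum_j(\mathcal P_jv_j-c_j\psi_j)=\sum_j\Big(v_j'-c_j\big(\psi_j-\zeta_jR'(\theta_j)\big)\Big)$$
then satisfies the first estimate of the lemma.

*Step 3: the new error.* From (30) and $H\psi_j=\partial_jE$,
$$F(U+h)=-\lambda\omega^2v-\sum_j\Big((1-\mathcal P_j)f_j+B_j(1-\mathcal P_j)v_j+c_j\partial_jE\Big)+4Uh^2+\tfrac43h^3 .$$
When the strip shrinks by $\delta$, the operator $1-\mathcal P_j$ gains a factor $Ce^{-\delta N}\le C\lambda$. Since $H^s$ is an algebra, every term is bounded by $\Gamma\lambda^2$. ∎

### 5.3 Proof of Theorem 1

Set $\sigma_0=\kappa_0=\varepsilon$ and
$$\delta_n=2^{-n-3}\varepsilon,\qquad N_n=4^n\varepsilon^{-2},\qquad\lambda_n=\varepsilon^{M(5/4)^n}.$$
Define $\sigma_{n+1}$ and $\kappa_{n+1}$ as in Lemma 16. Then $\sigma_n>\varepsilon/2$. There is $C_1\ge1$, depending only on $\tau$, such that $\Gamma_n$ and $\kappa_{n+1}^{-1}$ are at most $\varepsilon^{-C_1(n+1)^2}$. We now choose $M$ such that
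$$M(5/4)^n\ge20\,C_1(n+1)^2\qquad\text{for all }n\ge0 ,$$
and then choose $\varepsilon_0$ small. For all $n$ we have
$$e^{-\delta_nN_n}\le\lambda_n\le(\varepsilon\kappa_n)^8,\qquad\Gamma_n\lambda_n^2\le\lambda_n^{15/8}=\lambda_{n+1}^{3/2},\qquad\text{and}\qquad\sum_n\kappa_{n+1}^{-4}\Gamma_n\lambda_n\le\varepsilon^3 .$$

By Lemma 11, the hypotheses of Lemma 16 hold at $n=0$ with $Y=0$. The inequalities above show that they hold at every later step, with $Y$ the sum of the preceding corrections $h_n$.

For every $\ell$ we have $\sum_n\kappa_{n+1}^{-\ell}\Gamma_n\lambda_n<\infty$. So $Y=\sum_nh_n$ converges in each norm $\|\langle X\rangle^\ell\,\cdot\,\|_{\varepsilon/2,0}$, and $U=U_{\rm app}+Y$ solves (6). It is smooth in $X$ by the equation. This proves (i) and (ii). The limit satisfies (12), so (iii) follows from (20). ∎

### 5.4 Proof of Theorem 2

For the exact solution we have $\mathsf e=0$ and $\tilde v=\bar v$. Taking $\lambda'=0$ and letting $\lambda\to0$ in Lemma 12 gives $Q(v,\bar v)\ge0$ on $\mathcal D$.

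To pass from the cylinder to the plane, let $\varphi\in C_c^\infty(\mathbb R^2)$ and consider the local diffeomorphism
$$(r,t)\mapsto(\varepsilon x+X_0+t,\ k\,n_1\cdot r+\phi_1,\ k\,n_2\cdot r+\phi_2)$$
from $\mathbb R^3$ to $\mathcal C$. It has constant Jacobian and takes $\nabla_r$ to $\nabla$. It is injective on $\{t=0\}$, because $b_1/b_2$ is irrational. So it is injective on a neighborhood of $\operatorname{supp}\varphi\times\{0\}$.

We may therefore take $v=\varphi(r)g(t)$, with $g^2$ tending to the Dirac mass at $0$. In the limit,
$$\int_{\mathbb R^2}|(1+\Delta)\varphi|^2+(3u^2-\varepsilon^2)|\varphi|^2\ge0 .$$
The linearized operator is self-adjoint and $C_c^\infty$ is a core for it, so the theorem follows. ∎

## A. Appendix

### A.1 Proof of Lemma 6

On $e^{\mathrm in\theta}$, the differential part of $\mathcal H(\beta)$ is $\ell_n^2$, where
$$\ell_n=\varepsilon^{-1}(1-k^2n^2)-2kn\beta_1-\beta_2 .$$
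The potential is $1+2\cos2\theta+O(\varepsilon^2)$.

Let $\beta$ be real. Since $\varepsilon\ell_n$ is quadratic in $n$ with leading coefficient $-k^2$, at most two integers satisfy $|\varepsilon\ell_n|<\frac14$. On the other modes $\ell_n^2\ge1/(16\varepsilon^2)$, so their coupling to the exceptional modes costs only $O(\varepsilon^2)$.

On the exceptional modes the potential is the identity, up to $O(\varepsilon^2)$, unless they are $n$ and $n+2$. In that case $\varepsilon(\ell_n-\ell_{n+2})=4k\big(k(n+1)+\varepsilon\beta_1\big)$ forces $n=-1$. The form on these two modes is then, up to $O(\varepsilon^2)$,
$$\ell_1^2|g_1|^2+\ell_{-1}^2|g_{-1}|^2+|g_1+g_{-1}|^2,\qquad\ell_{\pm1}=\mp2k\beta_1-\beta_2+O(\varepsilon^3).$$
In all cases,
$$\mathcal H(\beta)\ge c\min(1,|\beta|^2)-C\varepsilon^2. \tag{32}$$
The same reduction shows that $\mathcal H(0)$ has at most one eigenvalue below $\frac12$. Since $\mathcal H(0)R'=0$, this eigenvalue is $0$.

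For small complex $\beta$, the form of $\mathcal H(\beta)-\mathcal H(0)$ is $O(|\beta|)$ relative to $1+\mathcal H(0)$, uniformly in $\varepsilon$. Analytic perturbation theory [9, Ch. VII] therefore applies in a ball independent of $\varepsilon$. There, the small eigenvalue $\mu(\beta)$, its projection, and the inverse on the complementary subspace are holomorphic and uniformly bounded.

At $\beta=0$ we have $\partial_{\beta_1}\mu=0$ because $R'$ is real, and $\partial_{\beta_2}\mu=0$ by (2). So $\mu$ is a quadratic form plus a uniform $O(|\beta|^3)$. Using (32) on a small fixed real circle, we see that this quadratic form is uniformly positive. This gives the lower bound for small $|\beta|$, and (32) gives it elsewhere.

Finally $\mu(a_j\Xi,\varepsilon\Xi^2)=\mu_2\Xi^2+O(\Xi^3)$ with $\mu_2\ge c$. This gives the last assertion. ∎

### A.2 Proof of Lemma 10

Since $V\to1$ at both ends, it suffices to show that $A_1^2+A_2^2>\frac12$. Suppose instead that this function has a minimum at $X=0$ with
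$$p+q\le\tfrac12,\qquad p=A_1(0)^2,\quad q=A_2(0)^2 .$$
Exchanging the indices and reversing $X$ if necessary, we may assume $p\le q$. Rescale $X$ so that $A_1'(0)=-A_1(0)$. The system becomes $d_jA_j''=f_jA_j$, with $d_j>0$ and
$$f_1=A_1^2+2A_2^2-1,\qquad f_2=2A_1^2+A_2^2-1 .$$
Since $A_1A_1'+A_2A_2'=0$ at $0$, the tangent lines of $A_1$ and $A_2$ there are
$$L_1=\sqrt p\,(1-X),\qquad L_2=(q+pX)/\sqrt q .$$

The function $\rho=A_1/L_1$ on $[0,1)$ satisfies $\rho(0)=1$, $\rho'(0)=0$ and
$$d_1\big((1-X)^2\rho'\big)'=(1-X)^2f_1\rho. \tag{33}$$
As $f_1(0)<0$, it decreases at first. It tends to $+\infty$ as $X\to1$. So $\rho'$ has a first zero $X_1\in(0,1)$, and $A_1\le L_1$ on $[0,X_1]$.

We claim that also $A_2\le L_2$ on $[0,X_1]$. The convex function $2L_1^2+L_2^2-1$ is negative at $0$. At $1$ it equals $(p+q)^2/q-1\le2(p+q)-1\le0$. So it is negative on $[0,1)$. As long as $f_2<0$, the function $A_2$ is concave, hence $A_2\le L_2$, hence $f_2\le2L_1^2+L_2^2-1<0$. The claim follows by continuity.

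Using $2q-1\le-2p$ and $p\le q$, we get on $[0,X_1]$
$$f_1\le L_1^2+2L_2^2-1\le p\,(3X-1)(X+1).$$
Let $\Theta(X)=\int_0^X(1-t)^2(3t-1)(t+1)\,dt$. This function decreases, then increases, and $\Theta(1)=-\frac1{15}$. So $\Theta<0$ on $(0,1]$. Integrating (33), and using $\rho>0$ and $\rho'\le0$,
$$0=\int_0^{X_1}(1-X)^2f_1\rho\ \le\ p\int_0^{X_1}\rho\,\Theta'=p\,\rho(X_1)\Theta(X_1)-p\int_0^{X_1}\rho'\,\Theta\ <\ 0 .$$
This is a contradiction. ∎

### A.3 Proof of (26) and (27)

We have $[\mathcal L,w_i]g=2Dw_i\cdot\nabla g+\varepsilon(D\cdot Dw_i)g$, and
$$\mathcal L(w_iw_l\psi_i)=w_iw_l\chi_i+w_l[\mathcal L,w_i]\psi_i+w_i[\mathcal L,w_l]\psi_i+2\varepsilon\psi_i\,Dw_i\cdot Dw_l .$$
Subtract $\sum_{i,l}Q(w_iw_l\psi_i,\psi_l)=\sum_{i,l}\int w_iw_l\psi_i\partial_lE$ from $Q(w\psi,w\psi)$. The potential terms cancel, and there remains
$$\int G^2+\sum_{i,l}\int\Big(-2\varepsilon\psi_i\chi_l\,Dw_i\cdot Dw_l+w_l\big(\chi_l[\mathcal L,w_i]\psi_i-\chi_i[\mathcal L,w_i]\psi_l\big)\Big).$$
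Put $S_{il}=\chi_l\psi_i-\chi_i\psi_l$. In the last term, integrate $\varepsilon w_l(D\cdot Dw_i)S_{il}$ by parts. The contributions of $Dw_l\cdot Dw_i\,S_{il}$ sum to zero, by antisymmetry. What is left is $w_l\,Dw_i\cdot J_{il}$, with
$$J_{il}=2(\chi_l\nabla\psi_i-\chi_i\nabla\psi_l)-\nabla S_{il}=\chi_l\nabla\psi_i-\chi_i\nabla\psi_l+\psi_l\nabla\chi_i-\psi_i\nabla\chi_l .$$
This equals $\partial_iP_l-\partial_lP_i$. Finally, $D\cdot\nabla=\mathcal L-\varepsilon^{-1}$ gives
$$D\cdot J_{il}=\psi_l\mathcal L\chi_i-\psi_i\mathcal L\chi_l=\psi_lH\psi_i-\psi_iH\psi_l ,$$
which is the last relation in (27). ∎
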